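# Lipschitz regularity and Li–Yau inequalities on CD(K,N) spaces without infinitesimal Hilbertianity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the basic gradient estimates of geometric analysis follow from the curvature-dimension condition alone. On every CD(K,∞) space, the nonlinear heat flow satisfies the sharp Lipschitz bound and maps bounded functions to Lipschitz functions. On every CD(K,N) space with N finite, it satisfies the Li–Yau inequality, and p-harmonic functions are locally Lipschitz and obey the Cheng–Yau estimate. We assume no smoothness, infinitesimal Hilbertianity, strict convexity or non-branching.

## 1. Introduction

Throughout, $(X,d)$ is a complete separable metric space, and $m$ is a Borel measure with full support that is finite on bounded sets. The condition CD$(K,N)$, with $K\in\mathbb R$ and $1<N\le\infty$, is meant in the sense of Sturm [St]. The heat flow $H_t$ is the $L^2$ gradient flow of the Cheeger energy $\mathrm{Ch}(u)=\frac12\int|Du|^2\,dm$. It is nonlinear unless Ch is quadratic, in which case the space is called RCD.

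### Known results

Gradient estimates are known in two special classes of CD spaces.

*Smooth Finsler manifolds.* Ohta and Sturm [OS2] proved Bakry–Émery, Lipschitz, Li–Yau and Harnack estimates on compact manifolds, and asked whether completeness suffices. Noncompact versions appear in [Oh, Xq2] under extra hypotheses. In particular, Q. Xia [Xq2, Theorem 1.3] proves a general Li–Yau inequality assuming uniform convexity and smoothness of the norms, and $|Du_t|^2\in W^{1,2}$. Cheng–Yau estimates, with constants depending on uniform convexity and smoothness, are in [Xc, Xq1].

*RCD spaces.* Lipschitz regularization is proved in [AGS2, AGMR], the Li–Yau inequality in [GM, J2], and the Cheng–Yau estimate in [J1]. After [BV], Schulz and Violo [SV] obtained Lipschitz regularity and the Cheng–Yau estimate for $p$-harmonic functions for all $p\in(1,\infty)$.

Neither method applies to a general CD space. The first needs a smooth Bochner formula; see [G3, Appendix C] for the obstruction. The second starts from Wasserstein contraction of the heat flow, which fails on non-Euclidean normed spaces [OS1]. To my knowledge, the best regularity known on general CD$(K,N)$ spaces is Hölder continuity, which follows from doubling and the Poincaré inequality [Ra, KS].

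### New results

Write $Q_su(x)=\inf_y\{u(y)+d(x,y)^2/2s\}$. Let $\operatorname{lip}u$ be the local slope, and let $\mathrm{Lip}_{bs}$ be the Lipschitz functions with bounded support. Pointwise inequalities between $L^2$ functions hold outside a null set. A bound on a Lipschitz constant includes the existence of a Lipschitz representative.

**Theorem A.** *Let $X$ be CD$(K,\infty)$, let $t>0$, and put $I(t)=\int_0^te^{2Kr}dr$.*

1. *If $u\in L^2$ is Lipschitz, then $\operatorname{Lip}(H_tu)\le e^{-Kt}\operatorname{Lip}(u)$.*
2. *If $u\in L^2\cap L^\infty$, then $\sqrt{2I(t)}\operatorname{Lip}(H_tu)\le\|u\|_\infty$.*
3. *If $u\in\mathrm{Lip}_{bs}$ and $s>0$, then $H_tQ_su\le Q_{se^{2Kt}}H_tu$. Moreover, $|DH_tu|^2\le e^{-2Kt}G$ for every weak $L^2$ limit point $G$, as $\varepsilon\downarrow0$, of the bounded family*
$$\varepsilon^{-1}\big(H_tu-H_t(u-\varepsilon(\operatorname{lip}u)^2)\big).$$

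The last inequality is the Bakry–Émery estimate, with $G$ in the role of the linearized semigroup of [OS2].

**Theorem B.** *Let $X$ be CD$(K,N)$ with $N<\infty$. Let $0\le u\in L^2$, $u_t=H_tu$ and $T>0$. Let $a\in C^1((0,T])$ be positive, with $a(0+)=0$ and $\int_0^Ta'^2/a<\infty$. Then*
$$|Du_T|^2\le\mathsf A\,u_T\Delta u_T+\mathsf B\,u_T^2,$$
*where*
$$\mathsf A=1-\frac{2K}{a(T)}\int_0^Ta,\qquad \mathsf B=\frac N{8a(T)}\int_0^T\frac{(a'-2Ka)^2}{a}.$$
*For $K=0$, the choice $a=t^2$ gives the sharp constants $\mathsf A=1$ and $\mathsf B=N/2T$. For $K=0$ and $0<t_1<t_2$ we also have*
$$u_{t_1}(x)\le u_{t_2}(y)\Big(\frac{t_2}{t_1}\Big)^{N/2}\exp\frac{d(x,y)^2}{4(t_2-t_1)}.\tag{1.1}$$

We say that $u\in W^{1,p}_{\rm loc}(\Omega)$ solves $-\Delta_pu=F$ if
$$\frac1p\int_\Omega\big(|D(u+\phi)|^p-|Du|^p\big)\,dm\ge\int_\Omega F\phi\,dm\tag{1.2}$$
for all bounded $\phi\in W^{1,p}$ with compact support in $\Omega$. When $F=0$, we call $u$ $p$-harmonic.

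**Theorem C.** *Let $X$ be CD$(K,N)$ with $K\le0$ and $N<\infty$. Let $1<p<\infty$ and $N<q<\infty$. If $u\in W^{1,p}(B_{3R})\cap L^\infty$ solves $-\Delta_pu=F\in L^q(B_{3R})$, then*
$$\operatorname{Lip}(u|_{B_R})\le C\left[\frac{\operatorname{osc}_{B_{3R}}u}{R}+\left(\frac{R\,\|F\|_{L^q(B_{3R})}}{m(B_{3R})^{1/q}}\right)^{1/(p-1)}\right],$$
*where $C=C(N,p,q,KR^2)$. Every positive $p$-harmonic function on $B_{2R}$ satisfies*
$$\sup_{B_R}\operatorname{lip}(\log u)\le C(N,p)\big(R^{-1}+\sqrt{|K|}\big).\tag{1.3}$$

Complete reversible Finsler manifolds with $\mathrm{Ric}_N\ge K$ are CD$(K,N)$ [Oh]. For them, these theorems remove the compactness assumption of [OS2], the extra hypotheses of [Xq2, Theorem 1.3], and the ellipticity constants in [Xc, Xq1]. Our distances are symmetric, so non-reversible Finsler metrics are not treated.

### Two limits on possible improvements

Consider $(\mathbb R^2,\|\cdot\|_\infty)$ with Lebesgue measure. This space is CD$(0,2)$, and $|Du|=|\partial_xu|+|\partial_yu|$.

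*Lipschitz regularity is optimal.* For any 1-Lipschitz $\theta$, the function $u=x+y+\theta(x-y)$ is $p$-harmonic. Indeed, $|Du|=2$ and $|D(u+\phi)|\ge2+\partial_x\phi+\partial_y\phi$. Thus there is no $C^1$ or $W^{2,1}$ estimate.

*Theorem B has no analogue for local solutions.* For small $\varepsilon>0$, consider near the space-time origin
$$u=3+y+\varepsilon(y^2+2t)\log(y^4+t^2).$$
Then $|\partial_tu-\partial_y^2u|\le\partial_yu$. So the field $\big(x(\partial_tu-\partial_y^2u),\partial_yu\big)$ lies in the subdifferential of $\frac12\|\cdot\|_1^2$ at $Du$, and its divergence is $\partial_tu$. Hence $u$ is a positive local solution, but $\partial_t\log u$ is unbounded below.

### Method

We measure, in an $L^{n+1}$ norm, the distance from a pair of solutions to the convex set of pairs satisfying $\varphi(x)-\psi(y)\le d(x,y)^2/2s+k$. The nearest pair consists of Kantorovich potentials, and the transported densities are powers of the residuals. In particular, both densities are Sobolev functions. Displacement convexity can therefore be differentiated at both ends, and monotonicity of the gradient replaces linearity. Theorem C then follows from a De Giorgi iteration on the distance to the $L$-Lipschitz functions.

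The argument draws on several existing ideas:

- invariant convex sets for gradient flows [Br];
- two-point maximum principles (see [AX, JL]) and penalized doubling of variables on spaces of measures [FK];
- the first variation of entropy [AGS2, G1];
- commutation with the Hopf–Lax semigroup [BGL];
- Lipschitz truncation in the manner of Acerbi and Fusco.

## 2. Preliminaries

Integrals over $X$ with no measure indicated are taken with respect to $m$.

**Calculus** [AGS1, G1, G2]. A Sobolev function has a differential $Df$, whose pointwise norm $|Df|$ is the minimal weak upper gradient. The differential is linear and local, and obeys the chain and Leibniz rules. For Lipschitz $f$, the function $|Df|$ is bounded a.e. by each one-sided slope. For covector fields put
$$[\omega,\xi]=\lim_{\varepsilon\downarrow0}\frac{|\xi+\varepsilon\omega|^2-|\xi|^2}{2\varepsilon}.$$
As for any norm, this is subadditive in $\omega$ and satisfies
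$$|[\omega,\xi]|\le|\omega||\xi|,\qquad[-\omega,-\xi]=[\omega,\xi],\qquad[\omega+a\xi,\xi]=[\omega,\xi]+a|\xi|^2.$$
Also $[a\omega,b\xi]=ab[\omega,\xi]$ for functions $a,b\ge0$. In particular,
$$[\xi'-\xi,\xi]\le|\xi|\,(|\xi'|-|\xi|).\tag{2.1}$$
For bounded $\phi\ge0$, the integral $\int\phi|Df|^2$ is lower semicontinuous along $L^2$-convergent sequences of bounded energy.

For bounded Lipschitz $g$, the Hopf–Lax semigroup satisfies $g-Q_sg\ge\frac12\int_0^s(\operatorname{lip}Q_rg)^2dr$ [AGS1, §3]. Hence, for bounded $\phi\ge0$ with bounded support,
$$\liminf_{s\downarrow0}\frac1s\int\phi\,(g-Q_sg)\ge\frac12\int\phi|Dg|^2.\tag{2.2}$$

**Heat flow** [Br, AGS1]. The map $H_t$ is an $L^2$ contraction, preserves order, and preserves constant upper and lower bounds. For $t>0$, the curve $u_t=H_tu$ is locally Lipschitz in $L^2$, has a right derivative $\Delta u_t$, and satisfies $\mathrm{Ch}(u_t)\le\|u\|_2^2/2t$. If $u\in W^{1,2}$, the curve is absolutely continuous up to $t=0$, and $\mathrm{Ch}(u_t)\uparrow\mathrm{Ch}(u)$ as $t\downarrow0$. For $\phi,z\in W^{1,2}$,
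$$-\int\phi\,\Delta u_t\le\int[D\phi,Du_t],\tag{2.3}$$
$$\tfrac12\|u_t-z\|_2^2-\tfrac12\|u-z\|_2^2\le t\big(\mathrm{Ch}(z)-\mathrm{Ch}(u_t)\big).\tag{2.4}$$

**Curvature.** CD spaces are length spaces, and CD$(K,N)$ implies CD$(K,\infty)$. Let $\varrho_0,\varrho_1$ be bounded densities with bounded support and equal mass. By homogeneity, the mass need not be one in what follows. There are a $W_2$-geodesic $(\varrho_rm)_{r\in[0,1]}$ and an optimal coupling $\hat\pi$ with the following properties.

If $N=\infty$, then
$$\int\varrho_r\log\varrho_r\le(1-r)\int\varrho_0\log\varrho_0+r\int\varrho_1\log\varrho_1-\frac K2r(1-r)\int d^2\,d\hat\pi,\tag{2.5}$$
and the $\varrho_r$ are uniformly bounded for small $r$ [AGMR, §4].

If $N<\infty$, then
$$\int\varrho_r^{1-1/N}\ge\int\Big(\sigma_{1-r}(d)\varrho_0(x)^{-1/N}+\sigma_r(d)\varrho_1(y)^{-1/N}\Big)d\hat\pi.\tag{2.6}$$
Here $d=d(x,y)$ and $\sigma_r(d)=\sin(rd\sqrt{K/N})/\sin(d\sqrt{K/N})$, with the usual meaning for $K\le0$. This follows from the definition in [St], whose coefficients dominate $\sigma_r$. For $K>0$, the Bonnet–Myers theorem keeps $d\sqrt{K/N}$ away from $\pi$.

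Every $W_2$-geodesic is induced by a measure $\Pi$ on geodesics of $X$ whose endpoint coupling is optimal.

**Finite dimension.** If $N<\infty$, then $X$ is proper and geodesic. It satisfies the Bishop–Gromov inequality [St] and a local $(1,1)$-Poincaré inequality [Ra]. This has the following consequences [Ch, HKST]:

- $|Df|=\operatorname{lip}f$ a.e. for Lipschitz $f$;
- the calculus above applies to $W^{1,p}$ and does not depend on $p$;
- Lipschitz functions are dense in $W^{1,p}$;
- balls support an $(\frac N{N-1},1)$-Poincaré inequality.

Finally, by [Ra, Theorem 1.3], densities supported in a set of diameter $\delta$ are joined by a geodesic with
$$\|\varrho_r\|_\infty\le e^{\sqrt{(N-1)|K|}\,\delta}\max(\|\varrho_0\|_\infty,\|\varrho_1\|_\infty).\tag{2.7}$$

## 3. Laplacian comparison for a pair of potentials

For $\alpha,\beta>0$ put $\kappa=(\alpha+\sqrt{\alpha\beta}+\beta)/3$. When $N=\infty$ we require $\alpha=\beta$ and read $N(\sqrt\alpha-\sqrt\beta)^2$ as zero.

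**Lemma 3.1.** *Let $X$ be CD$(K,N)$ and $s>0$. Let $\varphi,\psi$ be bounded Lipschitz functions with $\varphi(x)-\psi(y)\le d(x,y)^2/2s+k$, and let $\Gamma$ be the set where equality holds. Let $\pi$ be a measure concentrated on $\Gamma$, with boundedly supported marginals $\rho_0m$ and $\rho_1m$. Assume that $\rho_i^{1/4}\in W^{1,2}\cap L^\infty$, and that $\rho_i^{1/4}$ is Lipschitz if $N<\infty$. Then*
$$s|D\varphi|(x)=d(x,y)=s|D\psi|(y)\quad\pi\text{-a.e.},\tag{3.1}$$
*and*
$$-s\int\big(\alpha[D\rho_0,D\varphi]+\beta[D\rho_1,-D\psi]\big)\le\int\big(N(\sqrt\alpha-\sqrt\beta)^2-K\kappa d^2\big)\,d\pi.\tag{3.2}$$

*Proof.* The hypotheses are symmetric under $(\varphi,\psi,\rho_0,\rho_1)\mapsto(-\psi,-\varphi,\rho_1,\rho_0)$.

**Step 1: differentiation along the transport.** Take any measure concentrated on $\Gamma$ whose marginal densities $\varrho_0,\varrho_1$ are bounded with bounded support. It is optimal, and every optimal coupling of these marginals is concentrated on $\Gamma$. Let $\Pi$ induce the geodesic in (2.5) or (2.6), and put $\ell=d(\gamma_0,\gamma_1)$.

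Let $h$ be Sobolev on bounded sets, and Lipschitz if $N<\infty$. Then
$$\limsup_{r\downarrow0}\frac1r\int|h(\gamma_0)-h(\gamma_r)|\,d\Pi\le\int|Dh|(\gamma_0)\,\ell\,d\Pi.\tag{3.3}$$
For $N<\infty$, this follows from Fatou's lemma and $|Dh|=\operatorname{lip}h$. For $N=\infty$, the density bound makes $\Pi$ a test plan for small times. Hence
$$|h(\gamma_0)-h(\gamma_r)|\le\ell\int_0^r|Dh|(\gamma_\tau)\,d\tau\quad\Pi\text{-a.e.}\tag{3.4}$$
Approximating $|Dh|$ in $L^2$ by bounded continuous functions shows that $|Dh|(\gamma_\tau)\to|Dh|(\gamma_0)$ in $L^2(\Pi)$. This gives (3.3).

Since $(\gamma_0,\gamma_1)\in\Gamma$,
$$\varphi(\gamma_0)-\varphi(\gamma_r)\ge(2r-r^2)\ell^2/2s.\tag{3.5}$$
By (3.3) and Cauchy–Schwarz, $\int\ell^2d\Pi\le s^2\int|D\varphi|^2\varrho_0$. On the other hand, for $(x,y)\in\Gamma$ the ascending slope of $\varphi$ at $x$ is at most $d(x,y)/s$. Thus $s|D\varphi|(x)=d(x,y)$ a.e. for *every* optimal coupling of $\varrho_0,\varrho_1$. By symmetry, (3.1) holds for all these couplings. In particular it holds for $\pi$.

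Now apply (3.3) to $\varphi+\varepsilon h$ and subtract (3.5). Use $\ell=s|D\varphi|(\gamma_0)$, divide by $\varepsilon$, and let $\varepsilon\downarrow0$. We get
$$\limsup_{r\downarrow0}\frac1r\int\big(h(\gamma_0)-h(\gamma_r)\big)\,d\Pi\le s\int[Dh,D\varphi]\,\varrho_0.\tag{3.6}$$

**Step 2: differentiation of the entropy.** If $N=\infty$, set $U(\varrho)=\varrho\log\varrho$ and $\tilde\pi=\pi$. Otherwise set $U(\varrho)=-N\varrho^{1-1/N}$ and $\tilde\pi=\rho_0(x)^{1/(N-1)}\pi$. Apply Step 1 to $\tilde\pi$. In both cases its first marginal satisfies
$$\varrho_0U'(\varrho_0)-U(\varrho_0)=\rho_0=:z^4.$$
We claim that
$$\limsup_{r\downarrow0}\frac1r\int\big(U(\varrho_0)-U(\varrho_r)\big)\le s\int[D\rho_0,D\varphi].\tag{3.7}$$

Write $U'(\varrho_0)=\Phi(z)$, where $\Phi(z)=1+4\log z$ or $\Phi(z)=-(N-1)z^{-4/(N-1)}$. The function $\Phi$ is increasing and concave, and $\varrho_0\Phi'(z)=4z^3$. Let $B$ be a ball containing all the curves of $\Pi$. Convexity of $U$ gives
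$$U(\varrho_r)\ge\varrho_r\Phi(z\vee r)-(z\vee r)^4,\qquad U(\varrho_0)\le\varrho_0\Phi(z\vee r)-z^4.$$
Writing $z_r=z(\gamma_r)$, we obtain
$$\int\big(U(\varrho_0)-U(\varrho_r)\big)\le\int\big(\Phi(z_0\vee r)-\Phi(z_r\vee r)\big)d\Pi+r^4m(B).$$
Fix $\delta>0$. For $r<\delta$, split
$$\Phi(z\vee r)=\big(\Phi(z\vee\delta)-\Phi(\delta)\big)+\Phi((z\wedge\delta)\vee r).$$
By (3.6), the first summand contributes at most $s\int_{\{z>\delta\}}[D\rho_0,D\varphi]$ to the upper limit in (3.7).

Let $\mathcal R$ be the value of the second summand at $\gamma_0$ minus its value at $\gamma_r$. If $\mathcal R>0$, then $z_r\vee r<z_0\wedge\delta$ and $\mathcal R\le\Phi'(z_r\vee r)(z_0-z_r)$.

For $N<\infty$ we have $|z_0-z_r|\le Cr$, so $z_0\le C(z_r\vee r)$. Hence $\mathcal R\le Cr\Phi'(z_0)\mathbf 1_{\{z_0\le C\delta\}}$, and $\int\mathcal R\,d\Pi\le Cr\delta^3$.

For $N=\infty$, (3.4) gives $\|z_0-z_r\|_{L^2(\Pi)}\le Cr$. On the curves with $z_r\ge z_0/2$,
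$$\mathcal R\le8|z_0-z_r|\,z_0^{-1}\mathbf 1_{\{z_0\le2\delta\}}.$$
By Cauchy–Schwarz, the integral of this is at most $Cr\delta$. Every other curve has $z_0\le r^{1/3}$ or $|z_0-z_r|\ge r^{1/3}/2$. These curves have total mass $O(r^{4/3})$, and $\mathcal R\le4\log(\delta/r)$ on them. They contribute $o(r)$.

Letting $r\downarrow0$ and then $\delta\downarrow0$ proves (3.7).

**Step 3: curvature.** For $N=\infty$, (2.5) and (3.7) give
$$-s\int[D\rho_0,D\varphi]\le\int\rho_1\log\rho_1-\int\rho_0\log\rho_0-\frac K2\int d^2\,d\pi.$$
Adding the symmetric inequality proves (3.2).

For $N<\infty$, disintegrate $\pi$ with respect to $y$. By Jensen's inequality,
$$\varrho_1(y)^{1-1/N}=\Big(\rho_1(y)\int\rho_0^{1/(N-1)}d\pi_y\Big)^{1-1/N}\ge\rho_1(y)^{1-1/N}\int\rho_0^{1/N}d\pi_y.$$
Put $j=(\rho_0(x)/\rho_1(y))^{1/N}$. Both $\hat\pi$ and $\pi$ satisfy (3.1), so (2.6) gives
$$\int\varrho_r^{1-1/N}\ge\int\sigma_{1-r}(s|D\varphi|)\rho_0+\int\sigma_r(s|D\psi|)\varrho_1^{1-1/N}\ge\int\big(\sigma_{1-r}(d)+j\,\sigma_r(d)\big)d\pi.$$
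Equality holds at $r=0$. The derivatives $\mathsf c=\partial_r\sigma_r|_{r=1}$ and $\mathsf s=\partial_r\sigma_r|_{r=0}>0$ satisfy, for either sign of $K$, the elementary bounds
$$\mathsf c\le1-\frac{Kd^2}{3N},\qquad\mathsf s\ge1+\frac{Kd^2}{6N}.$$
By (3.7) and symmetry,
$$-s\int[D\rho_0,D\varphi]\le N\int(\mathsf c-\mathsf sj)\,d\pi,\qquad-s\int[D\rho_1,-D\psi]\le N\int(\mathsf c-\mathsf s/j)\,d\pi.$$
Multiply these by $\alpha$ and $\beta$, add, and use $\alpha j+\beta/j\ge2\sqrt{\alpha\beta}$. This proves (3.2). ∎

## 4. A two-point maximum principle

Put $\lambda_b(z)=b^{-1}\log(1+bz)$ for $b>0$, and $\lambda_0(z)=z$.

**Theorem 4.1.** *Let $X$ be CD$(K,N)$. Let $b_0,b_1\ge0$ and $u,v\in\mathrm{Lip}_{bs}$, with $\inf(1+b_0u)>0$ and $\inf(1+b_1v)>0$. Let $\tau_0,\tau_1\in C^1[0,T]$ vanish at $0$ and have positive derivatives $\alpha,\beta$. Assume either*

*(I) $\alpha\equiv\beta$, or (II) $N<\infty$ and $v\ge0$.*

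*Set $f_t=\lambda_{b_0}(H_{\tau_0(t)}u)$ and $g_t=\lambda_{b_1}(H_{\tau_1(t)}v)$. Let $s>0$ and $k\ge0$ be $C^1$ functions on $[0,T]$ with*
$$s'\le2(\beta b_1-\alpha b_0)+2K\kappa s,\qquad k'\ge N(\sqrt\alpha-\sqrt\beta)^2/s.\tag{4.1}$$
*If the inequality*
$$f_t(x)-g_t(y)\le c_t(x,y):=\frac{d(x,y)^2}{2s(t)}+k(t)\tag{4.2}$$
*holds at $t=0$, then it holds for every $t\in[0,T]$.*

*Proof.* In case (I) we use Lemma 3.1 with $N=\infty$. Theorem A(1) is deduced in §5 from case (I) alone. So in case (II) we may use that $f_t$ and $g_t$ are Lipschitz.

**Step 1: reductions.** By adding an arbitrarily small constant to $k$, we may assume $k\ge k(0)>0$.

Let $\rho\ge0$ be a bounded Sobolev function with bounded support. Testing (2.3) with $-\rho e^{-b_0f}$ and with $\rho e^{-b_1g}$ gives, for a.e. $t$,
$$\begin{aligned}\int\rho\,\partial_tf&\le\alpha\int\big([-D\rho,Df]+b_0\rho|Df|^2\big),\\ \int\rho\,\partial_t(-g)&\le\beta\int\big([-D\rho,D(-g)]-b_1\rho|Dg|^2\big).\end{aligned}\tag{4.3}$$

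We may also assume that $g_t\ge0$ outside a fixed ball $B_*$. This is automatic if $v\ge0$. Otherwise take $B_*\supset\operatorname{supp}v$, and replace $H_tv$ by the gradient flow of Ch restricted to $\{w\ge0\text{ outside }B_*\}$. This flow has the same time regularity. It stays between $0\wedge\inf v$ and $0\vee\sup v$, because truncation at these levels does not increase the restricted energy. It satisfies (2.3) for $\phi\ge0$, which is all that the second line of (4.3) uses.

As $B_*\uparrow X$, the restricted energies Mosco-converge to Ch, with recovery sequences given by cutoffs. Hence the flows converge in $L^2$ [At, Ch. 3], and (4.2) passes to the limit.

**Step 2: the nearest admissible pair.** Fix $M>\sup_t\max(\|f_t\|_\infty,\|g_t\|_\infty)$ and $n\ge4+2M(b_0+b_1)$. Fix $o\in X$ and $R\ge1$, and set
$$\eta=\min\{1,(2-d(\cdot,o)/R)_+\}^4.$$
Call a pair of bounded Borel functions admissible at time $t$ if $\varphi(x)-\psi(y)\le c_t(x,y)$ everywhere. Let $\mathcal E_R(t)$ be the infimum over admissible pairs of
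$$J_t(\varphi,\psi)=\frac1{n+1}\int\Big(\eta\,(f_t-\varphi)_+^{n+1}+(\psi-g_t)_+^{n+1}\Big).$$
By hypothesis, $\mathcal E_R(0)=0$.

Given an admissible pair, truncate both functions to $[-M,M]$ and then set
$$\hat\psi=(-M)\vee\sup_{x\in B_{2R}(o)}\big(\varphi(x)-c_t(x,\cdot)\big),\qquad\hat\varphi=M\wedge\inf_y\big(\hat\psi(y)+c_t(\cdot,y)\big).$$
The new pair is admissible, takes values in $[-M,M]$, and has no larger $J_t$. Both functions are $\Lambda$-Lipschitz, where $\Lambda=2\sqrt{M/\min s}$. Moreover, $\hat\psi=-M$ outside $B_{2R+r_*}(o)$, where $r_*=2\sqrt{M\max s}$. By separability, a minimizing sequence of such pairs has a pointwise convergent subsequence. Dominated convergence gives a minimizer $(\varphi,\psi)$ with the same properties.

Put
$$\rho_0=\eta(f_t-\varphi)_+^n,\qquad\rho_1=(\psi-g_t)_+^n.$$
These densities have the regularity required in Lemma 3.1. The first variation toward any admissible pair $(\tilde\varphi,\tilde\psi)$ gives
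$$\int\rho_0\tilde\varphi-\int\rho_1\tilde\psi\le\int\rho_0\varphi-\int\rho_1\psi.$$
Here the strict choice of $M$ keeps the integrands supported in a fixed ball under small uniform perturbations. Adding constants to the pair shows that $\int\rho_0=\int\rho_1$. By Kantorovich duality, $\rho_0m$ and $\rho_1m$ have a coupling $\pi$, possibly zero, that is concentrated on $\{\varphi(x)-\psi(y)=c_t(x,y)\}$.

For $\pi$-a.e. $(x,y)$ we have $d(x,y)\le r_*$ and $f_t(x)>g_t(y)+k(0)$. So, up to a null set, $\{\rho_0>0\}$ lies in the union of $\{f_t>k(0)\}$ and the closed $r_*$-neighbourhood of $B_*$. Since $f_t$ is bounded in $L^2$,
$$m(\{\rho_0>0\})\le C.\tag{4.4}$$
From here on, $C$ is independent of $R$ and $t$.

**Step 3: the time derivative.** The pair
$$\Big(k(t')+\frac{s(t)}{s(t')}(\varphi-k(t)),\ \frac{s(t)}{s(t')}\psi\Big)$$
is admissible at time $t'$. Use it as a competitor, and then exchange $t$ and $t'$. For nearby times this gives
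$$|\mathcal E_R(t')-\mathcal E_R(t)|\le C_R\big(|t'-t|+\|f_{t'}-f_t\|_2+\|g_{t'}-g_t\|_2\big).$$
So $\mathcal E_R$ is absolutely continuous. The value of the competitor touches $\mathcal E_R$ from above at $t'=t$. Hence, for a.e. $t$,
$$\mathcal E_R'=\int\rho_0\,\partial_tf-\int\rho_1\,\partial_tg+\int\Big(\frac{s'}{2s^2}d^2-k'\Big)d\pi.\tag{4.5}$$

**Step 4: from the solutions to the potentials.** Write $w=(f-\varphi)_+\le2M$ and $e=|Df|-|D\varphi|$. Then
$$D\rho_0=n\eta w^{n-1}(Df-D\varphi)+w^nD\eta.$$
Two applications of (2.1) give
$$[-D\rho_0,Df]+[D\rho_0,D\varphi]\le-n\eta w^{n-1}e^2+w^n|D\eta|(|Df|+\Lambda).$$
The last term vanishes outside $\{\rho_0>0\}$. By (4.4), the bound $|D\eta|\le4/R$ and the energy bound on $f_t$, its integral is at most $C/R$. Furthermore,
$$b_0\rho_0\big||Df|^2-|D\varphi|^2\big|\le b_0\eta w^n(e^2+2\Lambda|e|)\le n\eta w^{n-1}e^2+b_0^2\Lambda^2\eta w^{n+1}.$$
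Combining these with (4.3) and (3.1), we find
$$\int\rho_0\,\partial_tf\le-\alpha\int[D\rho_0,D\varphi]+\frac{\alpha b_0}{s^2}\int d^2\,d\pi+C\mathcal E_R+\frac CR.$$
The same computation for $-g$ and $-\psi$, with no cutoff, gives
$$-\int\rho_1\,\partial_tg\le-\beta\int[D\rho_1,-D\psi]-\frac{\beta b_1}{s^2}\int d^2\,d\pi+C\mathcal E_R.$$
Insert both inequalities in (4.5) and apply (3.2):
$$\mathcal E_R'\le C\mathcal E_R+\frac CR+\int\left(\frac{N(\sqrt\alpha-\sqrt\beta)^2}{s}-k'+\frac{s'+2(\alpha b_0-\beta b_1)-2K\kappa s}{2s^2}\,d^2\right)d\pi.$$
The integrand is nonpositive by (4.1). Gronwall's lemma gives $\mathcal E_R(t)\le C/R$.

Since $\mathcal E_R(t)$ is nondecreasing in $R$, it vanishes for every $R$. The minimizer therefore satisfies $f_t\le\varphi$ a.e. on $B_R(o)$ and $\psi\le g_t$ a.e. on $X$. Letting $R\to\infty$ proves (4.2). ∎

## 5. Proofs of Theorems A and B

An $L$-Lipschitz function in $L^2$, with $L>0$, is the $L^2$ limit of its truncations between $\pm L(R-d(\cdot,o))_+$. These truncations are $L$-Lipschitz and have bounded support. A bounded $L^2$ function is an $L^2$ limit of functions in $\mathrm{Lip}_{bs}$ with the same bound. Two-point inequalities pass to such limits.

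### Proof of Theorem A

We may assume $u\in\mathrm{Lip}_{bs}$. Put $L=\operatorname{Lip}(u)$. We use case (I) of Theorem 4.1, with $\tau_0=\tau_1=t$.

**(1)** Take $v=u$, $b_0=b_1=0$, $s=s_0e^{2Kt}$ and $k=s_0L^2/2$. Then
$$H_tu(x)-H_tu(y)\le\frac{e^{-2Kt}d(x,y)^2}{2s_0}+\frac{s_0L^2}2.$$
Now take the infimum over rational $s_0>0$.

**(2)** Let $M=\|u\|_\infty>0$ and $0<b<1/M$. Take $v=u$, $b_0=0$, $b_1=b$, and
$$s=s_0e^{2Kt}+2bI(t),\qquad k=\frac{s_0L^2}2+\frac{bM^2}{2(1-bM)}.$$
The last fraction bounds $u-\lambda_b(u)$, so (4.2) holds at $t=0$. Use $\lambda_b(z)\le z$ and let $s_0\downarrow0$:
$$H_tu(x)-H_tu(y)\le\frac{d^2}{4bI(t)}+\frac{bM^2}{2(1-bM)}.$$
For small $d=d(x,y)$, choose $b=d/(M\sqrt{2I(t)})$. The right side becomes $Md/\sqrt{2I(t)}+O(d^2)$. Since $X$ is a length space, (2) follows.

**(3)** Apply Theorem 4.1 to the pair $(Q_{s_0}u,u)$, with $b_0=b_1=k=0$ and $s=s_0e^{2Kt}$. This gives the commutation inequality.

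Directly from the definition, $(u-Q_{2\varepsilon}u)/\varepsilon$ is uniformly bounded and has uniformly bounded support for $\varepsilon\le1$. Its pointwise upper limit is at most $(\operatorname{lip}u)^2$. Order preservation and $L^2$ contraction therefore give
$$H_tu-Q_{2\varepsilon e^{2Kt}}H_tu\le H_tu-H_tQ_{2\varepsilon}u\le H_tu-H_t\big(u-\varepsilon(\operatorname{lip}u)^2\big)+o_{L^2}(\varepsilon).$$
Divide by $\varepsilon$ and apply (2.2). ∎

### Proof of Theorem B

First let $0\le u\in L^2$ be bounded and $L$-Lipschitz. We use case (II) of Theorem 4.1, with $v=u$ and $b_0=b_1=b=1/\delta$, where $\delta>0$. The initial inequality holds if $k(0)=s(0)L^2/2$. The truncation above removes the requirement of bounded support.

**The Harnack inequality.** Let $K=0$ and $\mu=1/t_1-1/t_2$. On $[0,t_1]$ take
$$\tau_0=t,\qquad\tau_1=\frac t{1-\mu t},\qquad s=s_0+2b(\tau_1-t),\qquad k=\frac{s_0L^2}2-\frac N{2b}\log(1-\mu t).$$
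Since $(\sqrt\beta-1)^2/(\tau_1-t)=\mu/(1-\mu t)$, condition (4.1) holds. At $t=t_1$ we have $\tau_1=t_2$. Letting $s_0\downarrow0$ gives
$$\log\frac{u_{t_1}(x)+\delta}{u_{t_2}(y)+\delta}\le\frac{d(x,y)^2}{4(t_2-t_1)}+\frac N2\log\frac{t_2}{t_1}.$$
Let $\delta\downarrow0$ and approximate general data in $L^2$. This proves (1.1).

**The differential inequality.** Suppose for the moment that $a\in C^1[0,T]$ is positive, including at $0$. Put
$$h(t)=a(t)-a(0)-2K\int_0^ta,\qquad\tau_0=t-\varepsilon h(t),\qquad\tau_1=t.$$
Define $s$ and $k$ by equality in (4.1), with $s(0)=2b\varepsilon a(0)$ and $k(0)=s(0)L^2/2$. As $\varepsilon\downarrow0$, we have $\kappa\to1$ and $s/(2b\varepsilon)\to a$ uniformly. In particular, $s>0$ for small $\varepsilon$. Also,
$$\frac{k(T)}\varepsilon\to b\,a(0)L^2+\frac N{8b}\int_0^T\frac{h'^2}a.$$
With $g=\lambda_b(u_T)$, inequality (4.2) gives
$$g-Q_{s(T)}g\le\lambda_b(u_T)-\lambda_b(u_{T-\varepsilon h(T)})+k(T).$$
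Suppose that $t\mapsto u_t$ is differentiable in $L^2$ at $T$. Multiply by $b/\varepsilon$ and use (2.2):
$$a(T)\frac{|Du_T|^2}{(u_T+\delta)^2}\le h(T)\frac{\Delta u_T}{u_T+\delta}+b^2a(0)L^2+\frac N8\int_0^T\frac{h'^2}a.$$

For $a$ as in the theorem, approximate $\sqrt a$ in $H^1(0,T)$ by positive smooth functions. The term containing $L$ disappears in the limit. We apply the result to each initial datum $u_\tau$, $\tau\ge0$, which is again bounded and Lipschitz. This gives, for a.e. $t>T$,
$$4\big|D\sqrt{u_t+\delta}\big|^2\le\mathsf A\,\Delta u_t+\mathsf B\,(u_t+\delta).$$
Hence, for bounded $\phi\ge0$ with bounded support,
$$4\int_T^{T+\tau}\!\!\int\phi\big|D\sqrt{u_t+\delta}\big|^2dm\,dt\le\mathsf A\int\phi\,(u_{T+\tau}-u_T)+\mathsf B\int_T^{T+\tau}\!\!\int\phi\,(u_t+\delta)\,dm\,dt.$$
By $L^2$ contraction and lower semicontinuity, this extends to all $0\le u\in L^2$. Divide by $\tau$ and let $\tau\downarrow0$, using lower semicontinuity again. We obtain
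$$|Du_T|^2\le\mathsf A(u_T+\delta)\Delta u_T+\mathsf B(u_T+\delta)^2.$$
Finally let $\delta\downarrow0$. ∎

## 6. Proof of Theorem C

Rescale so that $R=1$ and $m(B_3)=1$. The balls $B_r$ have a common centre $o$. The constants $c,C>0$ depend only on $N,p,q$ and the rescaled $K$. Put
$$q'=\frac q{q-1},\qquad\nu=1+\frac1N-\frac1q>1.$$
We need a Lipschitz truncation that loses only an arbitrarily small amount in the Lipschitz constant.

**Lemma 6.1.** *Let $v\in W^{1,p}_{\rm loc}(X)$ satisfy $0\le v\le1$ and $|Dv|\le L+G$, where $0\le L\le2$ and $0\le G\in L^1$. For $0<h<1$ there is an $(L+h)$-Lipschitz function $\chi$ with*
$$\|v-\chi\|_{L^{q'}(B_2)}\le C\big(h^{-N-1}\|G\|_1\big)^\nu.$$

*Proof.* Let $\mathcal MG$ be the maximal function over radii at most $12$. Let $x,y\in B_2$ be Lebesgue points of $v$ at distance $d>0$, and let $0<\varepsilon<1/2$. The Poincaré inequality and telescoping give
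$$|v(x)-v_{B(x,\varepsilon d)}|\le C\varepsilon d\,(1+\mathcal MG(x)),$$
where $v_B$ denotes the mean of $v$ on $B$. The same holds at $y$.

Join the normalized measures on $B(x,\varepsilon d)$ and $B(y,\varepsilon d)$ by a geodesic satisfying (2.7). Its curves have length at most $(1+2\varepsilon)d$ and stay in $B(x,3d)$. By Bishop–Gromov, its densities are at most $C\varepsilon^{-N}/m(B(x,3d))$. Integrating $|Dv|$ along it gives
$$|v_{B(x,\varepsilon d)}-v_{B(y,\varepsilon d)}|\le(1+2\varepsilon)\,d\,\big(L+C\varepsilon^{-N}\mathcal MG(x)\big).$$
Take $\varepsilon$ to be a small multiple of $h$. For a sufficiently small $c$, the function $v$ is then $(L+h)$-Lipschitz on its Lebesgue points in $B_2\setminus\Omega$, where
$$\Omega=\{x\in B_2:\mathcal MG(x)>ch^{N+1}\}.$$
Extend this restriction to an $(L+h)$-Lipschitz function $\chi:X\to[0,1]$.

Put $Y=h^{-N-1}\|G\|_1$. The weak maximal inequality gives $m(\Omega)\le CY$. If $m(\Omega)>m(B_2)/2$, then $Y\ge c$ and the claim is trivial. Otherwise, the Sobolev–Poincaré inequality and locality give
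$$\|v-\chi\|_{L^{N/(N-1)}(B_2)}\le C\int_\Omega(1+G)\le CY.$$
Hölder's inequality on $\Omega$ supplies the remaining factor $m(\Omega)^{1/N-1/q}$. ∎

By homogeneity, the first estimate of Theorem C reduces to the following claim. There is $\varepsilon_0\in(0,1)$ such that, if $0\le u\le\varepsilon_0$ and $\|F\|_q\le1$, then $u$ is $2$-Lipschitz on $B_1$. Define
$$Z(r,L)=\inf\big\{\|u-\chi\|_{L^{q'}(B_r)}:\ \chi:X\to[0,1]\text{ is }L\text{-Lipschitz}\big\}\le\varepsilon_0.$$
Fix $\vartheta\in(1/\nu,1)$. We will prove that
$$Z(r,L+2h)\le Ch^{-C}Z(r+2h,L)^{\vartheta\nu}\tag{6.1}$$
whenever $1\le r<r+2h\le2$ and $1\le L<L+2h\le2$. Abbreviate $Z=Z(r+2h,L)$.

**Step 1: projection onto Lipschitz functions.** Let $\zeta:X\to[0,1]$ be a $1/h$-Lipschitz cutoff, equal to $1$ on $B_{r+h}$ and to $0$ outside $B_{r+2h}$. Put $\eta=\zeta^n$, where $n=p/(1-\vartheta)$.

Let $\varphi$ minimize $\int\eta(u-\varphi)^2$ among all $L$-Lipschitz functions. A minimizer with values in $[0,1]$ exists by truncation and Arzelà–Ascoli. Replacing it by $\varphi\wedge(3-d(\cdot,o))_+$, we may assume it has bounded support. Set
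$$w=u-\varphi,\qquad\rho=\eta w,\qquad E=\{\rho\ne0\}.$$
Then $|w|\le1$, and the first variation gives
$$\int\rho\chi\le\int\rho\varphi\quad\text{for all $L$-Lipschitz }\chi.\tag{6.2}$$

Thus $\int\rho=0$, and $\varphi/L$ is a Kantorovich potential from $\rho_+m$ to $\rho_-m$ for the cost $d$. These measures are mutually singular. An optimal coupling is therefore concentrated on pairs $x\ne y$ with $\varphi(x)-\varphi(y)=Ld(x,y)$. Along a geodesic joining such a pair, $\varphi$ is affine with slope $L$. Since $|D\varphi|=\operatorname{lip}\varphi$ a.e.,
$$|D\varphi|=L\quad\text{a.e. on }E.\tag{6.3}$$

Next let $\chi:X\to[0,1]$ be $L$-Lipschitz, and let $S:\mathbb R\to\mathbb R$ be nondecreasing and Lipschitz. For small $\varepsilon$, the function $\varphi+\varepsilon S(\chi-\varphi)$ is $L$-Lipschitz, since each of its increments is a convex combination of the increments of $\varphi$ and $\chi$. Hence $\int\rho\,S(\chi-\varphi)\le0$. By uniform approximation on $[-1,1]$, this also holds for $S(z)=|z|^{q'-1}\operatorname{sgn}z$. Therefore
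$$\int\eta|\chi-\varphi|^{q'}\le\int\eta\,|\chi-u|\,|\chi-\varphi|^{q'-1}.$$
Hölder's inequality and the triangle inequality now give
$$\|w\|_{L^{q'}(\eta m)}\le2Z.\tag{6.4}$$

**Step 2: the curvature inequality.** We first show that
$$\limsup_{t\downarrow0}\frac1t\int\rho\,(\varphi-H_t\varphi)\le\int[D\rho,D\varphi].\tag{6.5}$$
If $\rho$ is replaced by a function in $\mathrm{Lip}_{bs}$, then (2.4) with $z=\varphi+\varepsilon\rho$ gives
$$\varepsilon\int\rho\,(\varphi-H_t\varphi)\le t\big(\mathrm{Ch}(\varphi+\varepsilon\rho)-\mathrm{Ch}(H_t\varphi)\big).$$
Letting $t\downarrow0$ and then $\varepsilon\downarrow0$ proves (6.5) for such functions. For them, (2.3) and Theorem A(1) also give
$$\Big|\frac1t\int\rho\,(\varphi-H_t\varphi)\Big|\le e^{|K|t}L\int|D\rho|.$$
By density, both inequalities extend to compactly supported $\rho\in W^{1,p}$.

By Theorem A(1), the function $\chi=e^{Kt}H_t\varphi$ is allowed in (6.2). So the left side of (6.5) is at least $K\int\rho\varphi\ge-|K|\int\eta|w|$. On the right side, use $D\rho=\eta(Du-D\varphi)+wD\eta$ together with (2.1) and (6.3). Since $L\ge1$, we obtain
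$$\int_E\eta\,(L-|Du|)\le\int|w|\big(|D\eta|+|K|\eta\big).\tag{6.6}$$

**Step 3: a Caccioppoli inequality above the gradient level $L$.** On $E$, for $0<\varepsilon<1$,
$$|D(u-\varepsilon\rho)|\le|Du|+\varepsilon\big(\eta(L-|Du|)+|w||D\eta|\big).$$
Off $E$ we have $D\rho=0$ a.e. Testing (1.2) with $-\varepsilon\rho$ and letting $\varepsilon\downarrow0$ gives
$$\int_E\eta|Du|^{p-1}(|Du|-L)\le\int|w|\big(|D\eta||Du|^{p-1}+\eta|F|\big).$$
Add $L^{p-1}$ times (6.6):
$$\int_E\eta\big(|Du|^{p-1}-L^{p-1}\big)\big(|Du|-L\big)\le C\int|w|\Big(|D\eta|\big(1+|Du|^{p-1}\big)+\eta(1+|F|)\Big).\tag{6.7}$$

The integrand on the left is nonnegative. By locality, the set $A=\{\eta>0,\ |Du|>L+h\}$ lies in $E$ up to a null set. On $A$ the integrand is at least $ch^2\eta|Du|^p$.

On the right side, $|Du|\le2$ on $\{\eta>0\}\setminus A$. On $A$, we absorb the gradient term by Young's inequality, using $|D\eta|^p\eta^{1-p}\le Ch^{-p}\zeta^{n-p}$ and $|w|\le1$. This yields
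$$\int_A\eta|Du|^p\le Ch^{-3p}\int\big(\zeta^{n-p}|w|+\eta|F||w|\big).$$
Since $\zeta^{n-p}|w|\le(\eta|w|)^\vartheta$, Hölder's inequality and (6.4) give
$$\int_{B_{r+h}}(|Du|-L-h)_+\le Ch^{-3p}Z^\vartheta.\tag{6.8}$$

**Step 4: iteration.** Let $\zeta_1:X\to[0,1]$ be a $1/h$-Lipschitz cutoff, equal to $1$ on $B_r$ and to $0$ outside $B_{r+h}$. The function $v=\varphi+\zeta_1w$ is defined on $X$, takes values in $[0,1]$, and equals $u$ on $B_r$. It satisfies $|Dv|\le L+h+G$, where
$$G=\big((|Du|-L-h)_++|w|/h\big)\mathbf 1_{B_{r+h}}.$$
By (6.4) and (6.8), $\|G\|_1\le Ch^{-3p}Z^\vartheta$. Lemma 6.1 now proves (6.1).

Set $Z_i=Z(1+2^{-i},2-2^{-i})$ for $i\ge0$. Then
$$Z_{i+1}\le C^{i+1}Z_i^{\vartheta\nu},\qquad Z_0\le\varepsilon_0,\qquad\vartheta\nu>1.$$
For $\varepsilon_0$ small enough, $Z_i\to0$. So on $B_1$ the function $u$ is an $L^{q'}$ limit of $2$-Lipschitz functions, and hence has a $2$-Lipschitz representative. This proves the first estimate.

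For (1.3), let $x\in B_R$ and $r=c\min(R,|K|^{-1/2})$ with $c$ small. Positive $p$-harmonic functions are locally bounded and satisfy Harnack's inequality, with constants depending only on $p$ and on the doubling and Poincaré constants [KS]. Thus $\sup_{B(x,3r)}u\le C(N,p)\,u(x)$. The first estimate, applied on $B(x,3r)$, gives $\operatorname{lip}u(x)\le C(N,p)\,u(x)/r$. ∎
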